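\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Fix}{Fix}

\title{The Hofer--Zehnder Dichotomy for Symmetric Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a reversible Hamiltonian diffeomorphism of $\CP^n$ with more than $n+1$ symmetric fixed points, counted homologically, has infinitely many symmetric periodic orbits. We also prove that a reversible, centrally symmetric, strictly convex hypersurface in $\R^{2n}$ with finitely many brake orbits has exactly $n$ homologically essential ones. In the nondegenerate case, the number of brake orbits is therefore $n$ or infinity. These are higher-dimensional counterparts of theorems of Kang and of Frauenfelder and Kang. The proofs iterate the doubling construction behind the real Lagrangian Floer homology of Guth and Manolescu.
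\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Franks \cite{Franks}, an area and orientation preserving diffeomorphism of $S^2$ has either two or infinitely many periodic points. Hofer and Zehnder \cite{HZ} conjectured that this persists in higher dimensions: a Hamiltonian system with more periodic orbits than topology requires should have infinitely many. Shelukhin \cite{Shelukhin} proved a homological version of the conjecture for a class of manifolds including $\CP^n$, and Allais \cite{Allais} gave a proof for $\CP^n$ by generating functions. For Reeb flows, \c{C}ineli, Ginzburg, and G\"urel \cite{CGG} showed that a nondegenerate, dynamically convex, centrally symmetric hypersurface in $\R^{2n}$ has either $n$ or infinitely many closed orbits. They recently removed the symmetry assumption for $n=3$ \cite{CGG2}.

Many systems from mechanics are \emph{reversible}, meaning that an anti-symplectic involution $R$ reverses the direction of time. One then looks for \emph{symmetric} periodic orbits, those preserved by $R$. On an energy hypersurface they are called \emph{brake orbits}. Kang \cite{Kang} proved a version of Franks' theorem for symmetric periodic points on the disk and the annulus; see also \cite{LWY}. Frauenfelder and Kang \cite{FK} deduced that a reversible, dynamically convex hypersurface in $\R^4$ has either two or infinitely many brake orbits. Both results depend on the topology of curves in the plane.

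In higher dimensions, the literature has concentrated on lower bounds. For maps, the bound comes from the Arnold--Givental conjecture, now proved in general by Bai, Shelukhin, Wang, and Xu \cite{BSWX}. For flows, the question goes back to Seifert \cite{Seifert}, who suggested that a potential well in $\R^n$ carries at least $n$ brake orbits; see \cite{GGP} for that setting. Following work of Long, Zhang, and Zhu \cite{LZZ}, C.~Liu and Zhang \cite{LZ} obtained $n$ brake orbits on every reversible, centrally symmetric, strictly convex hypersurface. Convexity has since been relaxed to index conditions, at the cost of assuming nondegeneracy; see \cite{KKK} and the account of P.~Liu and Xie \cite{LX}.

To our knowledge, the Hofer--Zehnder dichotomy for symmetric orbits has remained open beyond the lowest dimension. It does not follow from \cite{Shelukhin} or \cite{CGG}, because the orbits found there need not be symmetric. In fact, unlike in Kang's setting, a system can have infinitely many periodic orbits and only the minimal number of symmetric ones; see Section~\ref{sec:examples}.

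Our starting point is the real Lagrangian Floer homology of Guth and Manolescu \cite{GM}. Given a Lagrangian $\Lambda$ in a symplectic manifold $M$ with an anti-symplectic involution $R$, they regard the Floer theory of $(\Lambda,M^R)$ as the invariant part of the Floer theory of $(\Lambda,R\Lambda)$. Hendricks \cite{Hendricks} related the two theories by localization in the Heegaard Floer setting. We exploit the fact that when $\Lambda$ is a Hamiltonian image of $M^R$, the pair $(\Lambda,R\Lambda)$ is isomorphic to a pair of the first kind, so the doubling can be repeated indefinitely. Every generator in the resulting tower is a symmetric orbit, and consecutive stages are related by a Smith inequality. We carry this out with generating functions, so all the spaces involved are finite-dimensional.

Let $R$ denote complex conjugation, and write $\psi^*=R\psi^{-1}R$. We call a Hamiltonian diffeomorphism $f$ of $\CP^n$ \emph{reversible} if $f=\psi^*\psi$ for some Hamiltonian diffeomorphism $\psi$. This holds for the time-one map of a one-periodic Hamiltonian with $K_{-s}\circ R=K_s$, where $\psi$ is the time-$1/2$ map. It also holds for the square of any Hamiltonian diffeomorphism $g$ with $RgR=g^{-1}$. The symmetric fixed points of $f$ are the points of $\RP^n\cap\psi^{-1}(\RP^n)$. When there are finitely many, each has a \emph{multiplicity}, the rank of a local cohomology group (Definition~\ref{def:mult}). A nondegenerate fixed point has multiplicity one, and the multiplicities add up to at least $n+1$.

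\begin{theorem}\label{thm:maps}
If a reversible Hamiltonian diffeomorphism of $\CP^n$ has more than $n+1$ symmetric fixed points, counted with multiplicity, then it has infinitely many symmetric periodic orbits.
\end{theorem}

In particular, $n+2$ nondegenerate symmetric fixed points suffice, whatever the other periodic points look like. The proof also gives a growth rate.

\begin{theorem}\label{thm:growth}
Let $f$ be a reversible Hamiltonian diffeomorphism of $\CP^n$ whose symmetric periodic points are nondegenerate for all their periods. Then exactly one of the following holds:
\begin{enumerate}
\item $f$ has precisely $n+1$ symmetric periodic orbits, and they are fixed points;
\item there is $c>0$ such that, for all large $T$, $f$ has at least $cT$ symmetric periodic orbits of period at most $T$.
\end{enumerate}
\end{theorem}

For flows, consider a smooth closed hypersurface $\Sigma\subset\C^n$ which is strictly star-shaped about the origin and satisfies $\Sigma=R\Sigma=-\Sigma$. We assume that $\Sigma$ is \emph{real dynamically convex}. This index condition (Definition~\ref{def:dc}) holds whenever $\Sigma$ is strictly convex. A brake orbit is \emph{essential} if its sufficiently divisible iterates have nonzero local cohomology (Definition~\ref{def:essential}). This is automatic if the orbit and its iterates are nondegenerate.

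\begin{theorem}\label{thm:flows}
If such a hypersurface $\Sigma\subset\C^n$ has finitely many brake orbits, then exactly $n$ of them are essential. These $n$ orbits are invariant under $z\mapsto-z$, and the ratio of the periods of any two of them is irrational.
\end{theorem}

\begin{corollary}\label{cor:flows}
Let $\Sigma$ be as above. Then $\Sigma$ has at least $n$ brake orbits. If its brake orbits and their iterates are nondegenerate, then it has either exactly $n$ or infinitely many.
\end{corollary}

The first assertion extends the theorem of \cite{LZ} beyond the convex case, with no nondegeneracy hypothesis. The second is new for $n\ge3$, even for the equation $\ddot q=-\nabla W(q)$ with an even, strictly convex potential $W$.

Several parts of the argument have predecessors. Playing a Smith inequality against a uniform bound, as we do for Theorem~\ref{thm:maps}, is Shelukhin's strategy. Combining a Smith inequality with index recurrence, as we do for Theorem~\ref{thm:flows}, is the strategy of \cite{CGG}. Both rely on rotating loops, and a space of chords has no rotations. For maps, we obtain growth instead from the two components of the fixed set of a reflection on projective space. For flows, there is a further difficulty: the Euler characteristic of the filtered theory changes at every nondegenerate chord. We recover it by comparing two recurrence times.

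Our results have two limitations. They do not control orbits whose local cohomology vanishes, and we do not know whether Theorem~\ref{thm:flows} holds without central symmetry.

\subsection*{Outline.} In Section~\ref{sec:gf} we set up the generating function model, and prove the doubling inequality and a bound on torsion. In Section~\ref{sec:chords} we study chords and their iterates. Section~\ref{sec:maps} contains the proofs of Theorems~\ref{thm:maps} and~\ref{thm:growth}, and Section~\ref{sec:flows} that of Theorem~\ref{thm:flows}. We end with examples in Section~\ref{sec:examples}.

\section{Real generating function cohomology}\label{sec:gf}

Throughout, cohomology has coefficients in $\F=\Z/2$. We write points of $\C^N$ as $z=q+ip$, and let $L=\R^N$ be the fixed set of $R$. Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$, so the flow of $\pi|z|^2/2$ is $\rho_t(z)=e^{-\pi it}z$. The first three subsections adapt constructions of Chaperon, Givental, and Th\'eret \cite{Chaperon,Givental,Theret}.

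\subsection{Conical functions}
A function $F$ on a finite-dimensional real vector space $E$ is \emph{conical} if its gradient is Lipschitz and $F(\lambda\xi)=\lambda^2F(\xi)$ for all $\lambda\in\R$. It is \emph{regular} if the origin is its only critical point. Let $U(F)=\{F<0\}$, and let $X(F)$ be the image of $U(F)$ in the real projective space $\PP(E)$. If $F$ is regular, then $X(F)$ is the interior of a compact manifold with boundary. In that case we set
\[
V(F)=H^*(E,U(F)),\qquad A(F)=H^*_{\{\pm1\}}(E,U(F)).
\]
The second group is Borel cohomology, a module over $\F[u]=H^*(\RP^\infty)$. There are exact triangles
\[
A(F)\to\F[u]\to H^*(X(F))\to A(F),\qquad A(F)\xrightarrow{\,u\,}A(F)\to V(F)\to A(F).
\]
Thus $A(F)$ is finitely generated of rank one. If its torsion submodule has $e$ cyclic summands, then
\begin{equation}\label{eq:odd}
\dim V(F)=1+2e.
\end{equation}
Let $b(F)$ be the dimension over $\F$ of the torsion submodule, and let $h(F)$ be the rank of the map $\F[u]\to H^*(X(F))$. The cokernel of this map has dimension $b(F)$, so
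\begin{equation}\label{eq:hb}
\dim H^*(X(F))=h+b,\qquad \dim H^*(\PP(E),X(F))=\dim E-h+b.
\end{equation}

In a $C^1$ family $F_\lambda$ of regular conical functions, the sets $U(F_\lambda)$ form an equivariantly trivial bundle, so all these invariants are constant. If $F'_\lambda\le F_\lambda$ is a second such family, then the rank of the restriction map $V(F'_\lambda)\to V(F_\lambda)$ is constant as well.

\begin{lemma}\label{lem:kunneth}
For regular conical functions $F$ and $F'$, the module $A(F)\otimes_{\F[u]}A(F')$ embeds in $A(F\oplus F')$. Adding a nondegenerate quadratic form of index $i$ in new variables shifts the gradings of $V$ and $A$ by $i$, increases $h$ by $i$, and preserves $b$.
\end{lemma}

\begin{proof}
The set $U(F\oplus F')$ lies in $W=(U(F)\times E')\cup(E\times U(F'))$. Put $F_-=\max(-F,0)$, and define $\alpha=F_-/(F_-+F'_-)$ on $W$. The map $(\xi,\xi')\mapsto(\alpha\xi,(1-\alpha)\xi')$ takes $W$ into $U(F\oplus F')$. The straight-line homotopy from the identity to this map preserves both sets, so the inclusion is an equivariant homotopy equivalence.

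The Borel cohomology of $(E\times E',W)$ for the group $\{\pm1\}^2$ is $A(F)\otimes_\F A(F')$. By the Gysin sequence for the diagonal subgroup, its quotient by $u\otimes1+1\otimes u$ embeds in $A(F\oplus F')$. This proves the first claim. The second follows from the Thom isomorphism.
\end{proof}

We will use the following observation twice. Let $G(\xi,v)$ be conical on $E\times\R^N$, with $G(\xi,0)$ regular. Then the functions
\begin{equation}\label{eq:multiplier}
G(\xi,\lambda v)+P\cdot v,\qquad \lambda\in[0,1],
\end{equation}
are regular on $E\times\R^N\times\R^N$. Indeed, at a critical point we find successively that $v=0$, $\xi=0$, and $P=0$. Hence $G(\xi,v)+P\cdot v$ has the same invariants as $G(\xi,0)$, up to a shift by $N$.

\subsection{Chains}
Our Hamiltonians $K_s$, $s\in[0,1]$, will be conical on $\C^N$, smooth away from the origin, and piecewise smooth in $s$. Let $\cG$ be the group of the isotopies they generate, up to homotopy with fixed endpoints. We use the same letter for $\Phi\in\cG$ and its time-one map, and we call $\Phi$ \emph{regular} if $\Phi(L)\cap L=\{0\}$.

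Suppose that a time-one map $\psi(q,p)=(Q,P)$ is $C^1$-close to the identity on the unit sphere. Then it has unique conical generating functions $g^+_\psi(q,P)$ and $g^-_\psi(Q,p)$, characterized by
\[
Q-q=\partial_Pg^+_\psi=\partial_pg^-_\psi,\qquad p-P=\partial_qg^+_\psi=\partial_Qg^-_\psi.
\]
These equations give
\begin{equation}\label{eq:sym}
g^{\mp}_{\psi^{-1}}=-g^{\pm}_\psi,\qquad g^{\mp}_{\psi^*}=g^\pm_\psi\circ R.
\end{equation}

A \emph{chain} for $\Phi$ is a sequence $c=(\psi_1,\dots,\psi_{2k})$ of such maps, obtained from a fine subdivision of an isotopy representing $\Phi$. Thus $\Phi=\psi_{2k}\cdots\psi_1$. Let $E_k=(\R^N)^{2k+1}$, with coordinates $(q_0,P_1,q_1,\dots,P_k,q_k)$, and define
\[
F_c=\sum_{j=1}^k\Bigl(P_j\cdot(q_j-q_{j-1})-g^+_{\psi_{2j-1}}(q_{j-1},P_j)-g^-_{\psi_{2j}}(q_j,P_j)\Bigr).
\]
Write $S_j$ for the $j$th summand. The solutions of $\partial_{P_j}S_j=0$ parametrize the graph of $\psi_{2j}\psi_{2j-1}$, which takes $(q_{j-1},-\partial_{q_{j-1}}S_j)$ to $(q_j,\partial_{q_j}S_j)$. Consequently, the points that are critical in all variables other than $q_0$ and $q_k$ are the trajectories of the chain. Their initial and final momenta are $-\partial_{q_0}F_c$ and $\partial_{q_k}F_c$.

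It follows that the critical points of $F_c$ correspond to the points of $L\cap\Phi^{-1}(L)$. Near a nonzero critical point, $F_c$ is smooth, and the kernel of its Hessian is identified with $L\cap(d\Phi)^{-1}(L)$. Likewise, the critical points of
\[
F_c^0:=F_c|_{\{q_k=0\}}
\]
correspond to the points of $L\cap\Phi^{-1}(iL)$.

If the Hamiltonian depends on a parameter $\lambda$, the Hamilton--Jacobi equation expresses $\partial_\lambda g^\pm$ as the integral of $\partial_\lambda K$ along the corresponding short trajectory. Hence $F_c$ decreases as $K$ increases.

\subsection{Invariance}
For regular $\Phi$, set
\begin{gather*}
V^j(\Phi)=V^{j+kN}(F_c),\qquad A^j(\Phi)=A^{j+kN}(F_c),\\
h(\Phi)=h(F_c)-kN,\qquad b(\Phi)=b(F_c).
\end{gather*}
The group $V(\Phi)$ is our model for the real Floer cohomology of $\Phi^{-1}(L)$.

\begin{proposition}\label{prop:invariance}
These invariants do not depend on the chain, and they have the following properties.
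\begin{enumerate}
\item For $0<t<1$, we have $V(\rho_t)=\F$ in degree $N$, and $A(\rho_t)$ is torsion free.
\item $b(\rho_1\Phi)=b(\Phi)$ and $h(\rho_1\Phi)=h(\Phi)+N$.
\item If $F_c^0$ is regular, then $\rho_{1/2}\Phi$ is regular and $b(\rho_{1/2}\Phi)=b(F_c^0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
After inserting pairs of identity maps, any two chains for $\Phi$ can be joined by a family of chains with constant composite. Such a family is regular. Inserting a pair of identity maps adds a term $P\cdot(q'-q)$, which is covered by \eqref{eq:multiplier}. This proves independence of the chain.

For small $t\ne0$, we can represent $\rho_t$ with $k=1$. The function is then a quadratic form, of index $2N$ if $t>0$ and of index $N$ if $t<0$. Since $\rho_t$ is regular for $t\notin\Z$, this gives (1), and also $h(\rho_{-1/2})=0$.

Next, let $r$ be a chain of rotations representing $\rho_t$. Then
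\[
F_{cr}(\xi,\eta)=F_c(\xi)+Q(q_k,\eta),
\]
where $Q=F_r$ is a quadratic form. The solutions of $\partial_\eta Q=0$ correspond bijectively to the points $(q,-\partial_qQ)$ of $\rho_{-t}(L)$.

If $t\in\Z$, then $\rho_{-t}(L)=L$. So $Q(0,\cdot)$ is nondegenerate, and
\begin{equation}\label{eq:tail}
Q(q,\eta)=Q(0,\eta-\eta(q))
\end{equation}
for a linear map $\eta(q)$. By Lemma~\ref{lem:kunneth}, composing with $\rho_1$ preserves $b$ and changes $h$ by a constant. Taking $\Phi=\rho_{-1/2}$ shows that the constant is $N$.

If $t=1/2$, then $\rho_{-t}(L)=iL$. So the kernel of $Q(0,\cdot)$ has dimension $N$ and pairs perfectly with the variable $q$. After a linear change of variables fixing $q$, the form $Q$ is the sum of $P\cdot q$ and a nondegenerate form in the remaining variables. Now (3) follows from \eqref{eq:multiplier}.
\end{proof}

\subsection{The doubling inequality}
The \emph{mirror} of a chain $c$ is $c^*=(\psi_{2k}^*,\dots,\psi_1^*)$. By \eqref{eq:sym}, the reflection
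\[
\iota(q_0,P_1,\dots,P_k,q_k)=(q_k,-P_k,\dots,-P_1,q_0)
\]
satisfies $F_{c^*}\circ\iota=F_c$. The concatenation $cc^*$ is a chain for $\Phi^*\Phi$, and it is its own mirror. The critical points of $F_{cc^*}$ correspond to $\Lambda\cap R\Lambda$, where $\Lambda=\Phi(L)$, and the invariant ones correspond to $\Lambda\cap L$. This is the correspondence of \cite[Section 2.1]{GM}.

\begin{proposition}\label{prop:smith}
If $\Phi^*\Phi$ is regular, then so are $\Phi$ and $\rho_{1/2}\Phi$, and
\[
\dim V(\Phi^*\Phi)\ge\dim V(\Phi),\qquad b(\Phi^*\Phi)\ge b(\Phi)+b(\rho_{1/2}\Phi).
\]
\end{proposition}

\begin{proof}
Let $F=F_{cc^*}$, and let $E=E^+\oplus E^-$ be the eigenspace decomposition of its domain under $\iota$. Recording the first half of a sequence identifies $F|_{E^+}$ with $2F_c$. Since $F$ is even, it also identifies $F|_{E^-}$ with $2F_c^0$. As $F$ is invariant under $\pm\iota$, a critical point of either restriction is critical for $F$. Hence both restrictions are regular.

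The Smith inequality \cite[Chapter III]{Bredon} says that, for an involution of a finite-dimensional pair with finite total cohomology, the total mod $2$ Betti number of the pair is at least that of the fixed pair. Applied to $(E,U(F))$, it gives the first inequality.

The fixed set of $\iota$ on $\PP(E)$ is $\PP(E^+)\sqcup\PP(E^-)$. Apply the Smith inequality to $X(F)$ and to $(\PP(E),X(F))$, and add the results. By \eqref{eq:hb}, the terms involving $h$ cancel, and we obtain
\[
\dim E+2b(F)\ge\dim E^++2b(F_c)+\dim E^-+2b(F_c^0).
\]
The second inequality now follows from Proposition~\ref{prop:invariance}(3).
\end{proof}

\subsection{A bound on torsion}
The next result plays the role of the boundary depth bounds of \cite{KS,Shelukhin}.

\begin{proposition}\label{prop:torsion}
For every regular $\Phi$, the torsion of $A(\Phi)$ is annihilated by $u^N$. Consequently, $b(\Phi)\le\frac N2\dim V(\Phi)$.
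\end{proposition}

\begin{proof}
Choose $\epsilon\in(0,1)$ so small that $\Phi'=\Phi\rho_{-\epsilon}$ is regular, and let $c$ and $c'$ be chains for $\Phi$ and $\Phi'$. Put $G=F_c\oplus(-F_{c'})$, with domain $E$. The module $A(-F_{c'})$ has a free summand, so $A(F_c)$ embeds in $A(G)$ by Lemma~\ref{lem:kunneth}.

Let $E'\subset E$ be the subspace where the final positions of the two sequences agree. It has codimension $N$. By \eqref{eq:sym}, reading the second sequence backwards identifies $G|_{E'}$ with the function of a chain for $(\Phi')^{-1}\Phi=\rho_\epsilon$. Thus $A(G|_{E'})$ is torsion free, and every torsion class $\alpha\in A(G)$ restricts to zero on $E'$.

Let $\theta\in H^N_{\{\pm1\}}(E,E\smallsetminus E')$ be the Thom class. Under the Thom isomorphism
\[
H^{*+N}_{\{\pm1\}}\bigl(E,\,U(G)\cup(E\smallsetminus E')\bigr)\cong A^*(G|_{E'}),
\]
the class $\alpha\smile\theta$ corresponds to $\alpha|_{E'}=0$. Its image in $A(G)$ is $u^N\alpha$, which therefore vanishes. The last assertion follows from \eqref{eq:odd}.
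\end{proof}

\section{Chords}\label{sec:chords}

\subsection{Local cohomology}
Let $H$ be an autonomous conical Hamiltonian which is positive away from the origin and satisfies $H\circ R=H$. Denote its flow by $\varphi^t$. Let $K_s$ be a Hamiltonian which Poisson commutes with $H$ and generates $\Phi$. Then $K+tH$ generates
\[
\Phi_t=\varphi^t\Phi.
\]
A \emph{chord at time $t$} is an open ray $x\subset L$ with $\Phi_t(x)\subset L$. We let $t$ range over an open interval, and assume that each compact subinterval contains the times of only finitely many chords. We call $t$ \emph{regular} if there is no chord at time $t$, and we then write $V_t=V(\Phi_t)$.

For $t$ in a compact interval, subdivide $[0,1]$ into $2k$ equal parts to obtain chains $c_t$ and functions $F_t$. Every variable occurs in one of the terms $g^\pm$, so $\partial_tF_t<0$ away from the origin. The sets $U_t=U(F_t)$ therefore increase with $t$. They are the sublevel sets of the function $\tau$ defined by $F_{\tau(\xi)}(\xi)=0$. We regard $\tau$ as a function on a region of the unit sphere. Its gradient is Lipschitz, its critical points are the chords, and it is smooth near them.

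Let $x$ be a chord at time $t$, identified with the corresponding critical ray of $F_t$. We write $\mu(x)+kN$ for the index of the Hessian of $F_t$ there, and $\nu(x)$ for its nullity. The nullity includes the radial direction, so $1\le\nu(x)\le N$. The \emph{local cohomology} of $x$ is the shifted critical group of $\tau$,
\[
C^j(x)=H^{j+kN}(U_t\cup x,U_t).
\]
We say that $x$ is \emph{visible} if $C(x)\neq0$, and \emph{nondegenerate} if $\nu(x)=1$.

We use the standard properties of critical groups \cite{GrM1}, \cite[Chapter 8]{MW}. The group $C(x)$ is finite-dimensional, and
\begin{equation}\label{eq:support}
C^j(x)=0\quad\text{unless}\quad\mu(x)\le j\le\mu(x)+\nu(x)-1.
\end{equation}
It is one-dimensional if $x$ is nondegenerate. Write $t\pm$ for regular times just above and below $t$, and let $C_t$ be the sum of $C(x)$ over the chords at time $t$. Up to the grading shift, $H^*(U_{t+},U_{t-})=C_t$, which gives an exact sequence
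\begin{equation}\label{eq:les}
\cdots\to V^j_{t+}\to V^j_{t-}\to C^j_t\to V^{j+1}_{t+}\to\cdots.
\end{equation}
Chords come in antipodal pairs, and $C(-x)\cong C(x)$. In the projective quotient, $H^*(X(F_{t+}),X(F_{t-}))$ has one summand $C(x)$ for each pair.

Critical groups are unchanged by deformations in which the critical point stays uniformly isolated, and adding nondegenerate variables shifts their grading. The proof of Proposition~\ref{prop:invariance} therefore shows that $C(x)$, $\mu(x)$, and $\nu(x)$ do not depend on the chains. It also shows that composing the family with $\rho_1$ only shifts the grading of $C(x)$.

\subsection{A vanishing result}
Fix $B>0$ with $BH\ge\pi|z|^2$. The following is an analogue for chords of the uniform vanishing of filtered symplectic homology \cite{GS}.

\begin{proposition}\label{prop:vanishing}
If $t$ and $t'$ are regular and $t'-t\ge B$, then the restriction map $V_{t'}\to V_t$ is zero. Hence, for every $j$,
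\[
\dim V^j_t\le\sum_{t<s<t'}\dim C^j_s,\qquad \dim V^{j+1}_{t'}\le\sum_{t<s<t'}\dim C^j_s.
\]
\end{proposition}

\begin{proof}
Since $H$ commutes with $K$, we may reparametrize $K+tH$ and $(t'-t)H$ independently without changing $\Phi_t$ or $\Phi_{t'}$. A deformation of this kind preserves the rank of the restriction map. So we may assume that the first Hamiltonian acts during $[0,1/2]$ and the second during $[1/2,1]$. By monotonicity,
\[
F_t=F_c+Q_0\ \ge\ F_c+Q_2\ \ge\ F_{t'}.
\]
Here $c$ is a chain for $\Phi_t$, and $Q_0(q,\eta)$ and $Q_2(q,\eta)$ are the quadratic forms of chains for $\rho_0$ and $\rho_2$. They share with $F_c$ only its last variable $q$. It suffices to show that the inclusion of $U(F_c+Q_0)$ in the nonempty set $U(F_c+Q_2)$ is null-homotopic.

Let $W$ be the negative space of $Q_0(0,\cdot)$, and let $i=\dim W$. By \eqref{eq:tail}, the set $U(F_c+Q_0)$ deformation retracts onto its intersection with the subspace $E'=\{\eta-\eta(q)\in W\}$. The pairs $(q,\eta)$ that occur in $E'$ form a space of dimension $N+i$. By Proposition~\ref{prop:invariance}(2), the form $Q_2(0,\cdot)$ has index $i+2N$. Hence there is a vector $w$ in the $\eta$ variables, with $Q_2(0,w)<0$, which is $Q_2$-orthogonal to all these pairs. For $\xi\in E'\cap U(F_c+Q_0)$ and $s\in[0,1]$, we get
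\[
(F_c+Q_2)\bigl((1-s)\xi+sw\bigr)=(1-s)^2(F_c+Q_2)(\xi)+s^2Q_2(0,w)<0.
\]
This is the required null-homotopy. The inequalities follow from the exact sequence of the triple $(E_k,U_{t'},U_t)$ and the Morse inequalities.
\end{proof}

\subsection{Iterates}\label{sec:iterates}
Let $c^{(m)}=cc^*cc^*\cdots$, with $m$ factors. If $c$ is a chain for $\Phi_t$, then $c^{(m)}$ is a chain for $\varphi^{mt}\Phi^{(m)}$, where $\Phi^{(m)}=\cdots\Phi\Phi^*\Phi$ also has $m$ factors. A chord $x$ at time $t$ extends by repeated reflection to a chord $x^m$ of this family at time $mt$. We assume that this family also has locally finitely many chords.

It is convenient to view $E_{mk}$ inside the space $\widehat E$ of bi-infinite sequences $(q_j,P_j)$ of period $2mk$. The sum defining $F_{c^{(2m)}}$ gives a function $\widehat F$ on $\widehat E$. It is invariant under the dihedral group $D$ generated by the reflections at the nodes $0$ and $k$. The fixed space of the first reflection is $E_{mk}$, where $\widehat F=2F_{c^{(m)}}$. The fixed space of $D$ is $E_k$, where $\widehat F=2mF_c$.

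The following lemma is the version for chords of an argument of Gromoll and Meyer \cite{GrM2}.

\begin{lemma}\label{lem:GM}
We have $\nu(x^m)\ge\nu(x)$. If equality holds, then
\[
C^{j+\mu(x^m)}(x^m)\cong C^{j+\mu(x)}(x)\quad\text{for all } j.
\]
In all cases, $\dim C(x^2)\equiv\dim C(x)\pmod 2$.
\end{lemma}

\begin{proof}
Write $E_{mk}=E_k\oplus W$, where $W$ is the kernel of averaging over $D$. At points of $E_k$, the differential of $\widehat F$ is $D$-invariant, so it vanishes on $W$. The same is then true for the function $\tau$ of the iterated family. Its restriction to $E_k$ is $m$ times the original function $\tau$.

The Hessian at $x^m$ therefore splits along $E_k\oplus W$, which gives the inequality. If the nullities agree, then the Hessian is nondegenerate on $W$. The isomorphism follows from the Morse lemma with parameters, applied on an affine hyperplane parallel to $W$ and transverse to the critical ray.

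Finally, the Euler characteristic of a critical group is the Poincar\'e--Hopf index of the gradient. For a function invariant under an involution, this index is congruent modulo $2$ to that of the restriction to the fixed set. Taking $m=2$ gives the last claim.
\end{proof}

\section{Symmetric periodic points in projective space}\label{sec:maps}

\subsection{Multiplicities}
In this section, $N=n+1$ and $H=\pi|z|^2/2$. Thus $\varphi^t=\rho_t$, and we may take $B=2$. Let $\psi$ be a Hamiltonian diffeomorphism of $\CP^n$, and fix a Hamiltonian generating it. This lifts to a conical, circle-invariant Hamiltonian on $\C^{n+1}$, which generates a lift $\Phi\in\cG$ of $\psi$. Put
\[
Z(\psi)=\RP^n\cap\psi^{-1}(\RP^n)=\RP^n\cap\Fix(\psi^*\psi).
\]
The two descriptions agree because, for $y\in\RP^n$, the equation $\psi^*\psi(y)=y$ is equivalent to $R\psi(y)=\psi(y)$.

Suppose that $Z(\psi)$ is finite. Each of its points gives one antipodal pair of chords of the family $\rho_t\Phi$ at every time in some coset of $\Z$. All chords arise in this way.

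\begin{definition}\label{def:mult}
The \emph{multiplicity} of a point of $Z(\psi)$ is $\dim C(x)$, where $x$ is any of the corresponding chords. We write $\cN(\psi)$ for the sum of the multiplicities.
\end{definition}

A transverse intersection point has multiplicity one. In particular, so does a point of $Z(\psi)$ which is nondegenerate as a fixed point of $\psi^*\psi$.

By Proposition~\ref{prop:invariance}, $t\mapsto b(\rho_t\Phi)$ is a step function of period one. We set
\[
\beta(\Phi)=\int_0^1b(\rho_t\Phi)\,dt.
\]

\begin{lemma}\label{lem:beta}
We have $\cN(\psi)\ge n+1$, with equality if $\beta(\Phi)=0$. Moreover,
\[
\beta(\Phi)\le2(n+1)\,\cN(\psi).
\]
\end{lemma}

\begin{proof}
Write $X_t=X(F_t)$. For regular $t$, we have $h(F_{t+1})=h(F_t)+n+1$. So the kernel of $H^*(X_{t+1})\to H^*(X_t)$ contains $n+1$ nonzero powers of $u$, and the Morse inequalities give $\cN(\psi)\ge n+1$.

If $\beta(\Phi)=0$, then $H^*(X_t)=\F[u]/(u^{h(F_t)})$ for all regular $t$, and the restriction maps are onto. Thus $H^*(X_{t+},X_{t-})$ has dimension $h(F_{t+})-h(F_{t-})$. Summing over a period gives $\cN(\psi)=n+1$.

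Between $t$ and $t+2$, each point of $Z(\psi)$ contributes four chords. Hence $\dim V_t\le4\,\cN(\psi)$ by Proposition~\ref{prop:vanishing}, and the last claim follows from Proposition~\ref{prop:torsion}.
\end{proof}

\subsection{Repeated doubling}
Let $f=\psi^*\psi$. Starting from $\psi_0=\psi$ and $\Psi_0=\Phi$, define
\[
\psi_{j+1}=\psi_j^*\psi_j,\qquad \Psi_{j+1}=\Psi_j^*\Psi_j.
\]
Then $\Psi_j$ is a lift of $\psi_j$. Since $f^*=f$, we have $\psi_{j+1}=f^{2^j}$, and so
\[
Z(\psi_j)=\RP^n\cap\Fix\bigl(f^{2^j}\bigr).
\]

\begin{proposition}\label{prop:growth}
Suppose that $\cN(\psi)>n+1$ and that every $Z(\psi_j)$ is finite. Then there is $c>0$ such that $\cN(\psi_j)\ge c\,2^j$ for all $j$.
\end{proposition}

\begin{proof}
We have $(\rho_t\Psi_j)^*(\rho_t\Psi_j)=\rho_{2t}\Psi_{j+1}$. By Proposition~\ref{prop:smith},
\[
b(\rho_{2t}\Psi_{j+1})\ge b(\rho_t\Psi_j)+b(\rho_{t+1/2}\Psi_j)
\]
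for all but finitely many $t\in[0,1]$. Integrating gives $\beta(\Psi_{j+1})\ge2\beta(\Psi_j)$. By Lemma~\ref{lem:beta}, we conclude that $2(n+1)\,\cN(\psi_j)\ge2^j\beta(\Phi)$, where $\beta(\Phi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
A periodic orbit which meets $\RP^n$ is symmetric. Suppose that there are only finitely many such orbits. Then the increasing sequence of sets $Z(\psi_j)$ stabilizes at a finite set. For a chord $x$ over a point of this set, the nullities of $x,x^2,x^4,\dots$ are nondecreasing and bounded, so they stabilize too. By Lemma~\ref{lem:GM}, so do the multiplicities. Hence $\cN(\psi_j)$ is bounded, contradicting Proposition~\ref{prop:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Every positive power of $f$ is reversible, since
\[
f^{2l}=(f^l)^*f^l,\qquad f^{2l+1}=(\psi f^l)^*(\psi f^l).
\]
By nondegeneracy, each set $\RP^n\cap\Fix(f^k)$ is finite and its points have multiplicity one. It has at least $n+1$ points by Lemma~\ref{lem:beta}.

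Suppose that it has more than $n+1$ points for some $k$. By Proposition~\ref{prop:growth}, the set $\RP^n\cap\Fix(f^{2^jk})$ has at least $c\,2^j$ points. If $y$ and $f^l(y)$ both lie in $\RP^n$, then $f^{2l}(y)=y$, so an orbit meets $\RP^n$ at most twice. This gives alternative (2). Otherwise, the only periodic points on $\RP^n$ are $n+1$ fixed points.

It remains to consider symmetric orbits which miss $\RP^n$. If $Ry=f^l(y)$, then $f^{\lfloor l/2\rfloor}(y)$ is fixed by $R$ or by $Rf=\psi^{-1}R\psi$, according to the parity of $l$. Conjugation by $\psi$ takes $Rf$ to $R$, and takes $f$ to the reversible map $\psi\psi^*$. It matches up the symmetric orbits of the two maps. Applying the previous paragraph to $\psi\psi^*$, we find that either (2) holds, or every periodic point on $\Fix(Rf)$ is fixed by $f$, and hence by $R$. In the latter case, (1) holds.
\end{proof}

\section{Brake orbits}\label{sec:flows}

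In this section, $N=n$ and $K=0$. We let $H$ be the conical function with $H^{-1}(1)=\Sigma$, and consider $\Phi_t=\varphi^t$ for $t>0$. A chord is now a trajectory on $\Sigma$ with both ends on $L$, and we refer to its time as its \emph{length}. The iterate $x^m$ is the trajectory with the same initial point and $m$ times the length.

A brake orbit of minimal period $2a$ meets $L$ in exactly two points. These are the initial points of two \emph{prime} chords $x$ and $\bar x$ of length $a$. Every chord is an iterate of a unique prime chord. The reflection $\iota$ preserves $F_t$. It fixes $x^m$ when $m$ is even, and exchanges $x^m$ with $\bar x^m$ when $m$ is odd.

\subsection{The index}
For a chord $x$, let $\mu'(x)+kn$ be the index of the Hessian of $F_t$ on the subspace $\{q_0=q_k=0\}$. Like $\mu(x)$, this number is independent of the chain.

\begin{definition}\label{def:dc}
The hypersurface $\Sigma$ is \emph{real dynamically convex} if $\mu(x)\ge n$ and $\mu'(x)\ge0$ for every chord $x$.
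\end{definition}

The integers $\mu$ and $\mu'$ are Maslov indices for the boundary conditions $L$ and $iL$. The definition is our normalization of the condition introduced in \cite{KKK}.

\begin{lemma}
A strictly convex $\Sigma$ is real dynamically convex.
\end{lemma}

\begin{proof}
Strict convexity means that the Hessian of $H$ is positive definite away from the origin. The same then holds for the functions $g^\pm$ of $\varphi^s$ with $s>0$ small, since $g^\pm=sH+O(s^2)$ in $C^2$ near the unit sphere. So the Hessian of $F_t$ at a chord is strictly less than that of the form $\sum P_j\cdot(q_j-q_{j-1})$. This form has index $kn$ and nullity $n$ on $E_k$. On $\{q_0=q_k=0\}$, it has index $(k-1)n$ and nullity $n$. Both inequalities follow.
\end{proof}

From now on, $\Sigma$ is real dynamically convex. We need a version for chords of Bott's iteration formula \cite{Bott}. Such formulas were developed in \cite{LZ0}; in our model the derivation is short.

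Fix a chord $x$, not necessarily prime, represented in $E_k$. Let $\Gamma$ be the linearization of the flow on $\R^{2n}$ over the closed trajectory $x^2$. Let $Q$ be the Hessian at $x^2$, extended to a Hermitian form on $E_{2k}\otimes\C$. For $\theta\in\R/\Z$, define $I(\theta)+2kn$ to be the index of $Q$ on the subspace
\[
W_\theta=\{q_{2k}=e^{2\pi i\theta}q_0\}.
\]
The kernel of $Q|_{W_\theta}$ is isomorphic to $\ker(\Gamma-e^{2\pi i\theta})$. Hence $I$ is locally constant away from the arguments of the unit eigenvalues of $\Gamma$. Set
\[
\Delta(x)=\int_0^{1/2}I(\theta)\,d\theta,\qquad I_+(x)=\lim_{\theta\searrow0}I(\theta).
\]

\begin{lemma}\label{lem:bott}
Let $\epsilon_m$ be $1$ for $m$ even and $0$ for $m$ odd. Then
\begin{align}
\mu(x^m)&=\mu(x)+\epsilon_m\bigl(\mu(x^2)-\mu(x)\bigr)+\sum_{0<j<m/2}I(j/m),\label{eq:bott}\\
\nu(x^m)&=\nu(x)+\epsilon_m\bigl(\nu(x^2)-\nu(x)\bigr)+\sum_{0<j<m/2}\dim_\C\ker(\Gamma-e^{2\pi ij/m}).\label{eq:bottnull}
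\end{align}
Furthermore, $\Delta(x)\ge0$, $I_+(x)\ge n+1$, and
\begin{equation}\label{eq:mean}
m\Delta(x)\le\mu(x^m),\qquad \mu(x^m)+\nu(x^m)\le m\Delta(x)+n.
\end{equation}
\end{lemma}

\begin{proof}
In the notation of Section~\ref{sec:iterates}, translation by $2k$ decomposes $\widehat E\otimes\C$ into the spaces $W_{j/m}$. They are orthogonal for the Hessian of $\widehat F$. The reflection at $0$ exchanges $W_\theta$ and $W_{-\theta}$. Its fixed space $E_{mk}\otimes\C$ therefore consists of one copy of $W_{j/m}$ for each $0<j<m/2$, the invariant part of $W_0$, and, if $m$ is even, the invariant part of $W_{1/2}$. The contributions of the last two pieces are read off from the cases $m=1,2$. This proves \eqref{eq:bott} and \eqref{eq:bottnull}. It also shows that $\mu(x^m)/m\to\Delta(x)$, so $\Delta(x)\ge0$.

The Hessian at $x^{lm}$ is the restriction of a direct sum of $l$ copies of the Hessian at $x^m$ to a subspace of codimension $(l-1)n$. Hence
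\[
\mu(x^{lm})\le l\mu(x^m),\qquad(\mu+\nu)(x^{lm})\ge l(\mu+\nu)(x^m)-(l-1)n.
\]
Dividing by $l$ and letting $l\to\infty$ gives \eqref{eq:mean}.

The invariant and anti-invariant parts of $W_0$ give $I(0)=\mu(x)+\mu'(x)\ge n$. It remains to show that $I_+(x)>I(0)$. Let $z$ be the initial point of $x$. The map $\Gamma$ fixes both $z$ and the Hamiltonian vector $X_H(z)$, and their symplectic product is $\pm2H(z)\ne0$. Let $v\in\ker Q|_{W_0}$ be the linearized trajectory with initial value
\[
(q,p)=z\pm\sqrt{-1}\,X_H(z)\in\R^{2n}\otimes\C.
\]
Define $v_\theta\in W_\theta$ by multiplying the last coordinate of $v$ by $e^{2\pi i\theta}$. Only boundary terms contribute to $Q(v,\cdot)$, so
\[
Q(v_\theta,v_\theta)=2\operatorname{Re}\bigl((e^{2\pi i\theta}-1)\,q\cdot\bar p\bigr)+O(\theta^2)=-4\pi\theta\operatorname{Im}(q\cdot\bar p)+O(\theta^2).
\]
For one choice of the sign, $\operatorname{Im}(q\cdot\bar p)=2H(z)>0$. Move a maximal negative subspace of $W_0$ into $W_\theta$ in the same way. It stays uniformly negative definite, and its pairing with $v_\theta$ is $O(\theta)$. Together with $v_\theta$, it therefore spans a negative definite subspace for small $\theta>0$.
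\end{proof}

\subsection{Recurrence}
Assume now that $\Sigma$ has finitely many brake orbits. Let $x_1,\dots,x_s$ be a finite list of chords containing all the prime ones. Write $a_j$ for the length of $x_j$, and $\Delta_j=\Delta(x_j)$.

For each chord on the list, let $0=\theta_0<\dots<\theta_r=1/2$ consist of $0$, $1/2$, and all $\theta\in(0,1/2)$ for which $e^{2\pi i\theta}$ is an eigenvalue of $\Gamma$. Choose a positive integer $\kappa$ such that $\kappa\theta_i\in2\Z$ whenever $\theta_i$ is rational, for every chord on the list. By \eqref{eq:bottnull}, the chords $x_j^m$ and $x_j^{\gcd(m,\kappa)}$ have the same nullity. Lemma~\ref{lem:GM} then shows that
\begin{equation}\label{eq:periodic}
C^{*+\mu(x_j^m)}(x_j^m)\ \text{ depends only on $j$ and }\gcd(m,\kappa).
\end{equation}

\begin{definition}\label{def:essential}
A brake orbit is \emph{essential} if, for one of its two prime chords $x$, the iterate $x^m$ is visible for all sufficiently divisible $m$. By \eqref{eq:periodic}, this means that $x^\kappa$ is visible.
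\end{definition}

The next lemma is a form of the common index jump theorem of Long and Zhu \cite{LongZhu}; compare \cite{LZ0,CGG}.

\begin{lemma}\label{lem:recurrence}
Given $\epsilon>0$ and $\ell_0\ge1$, there is an unbounded set of times $T>0$, with bounded gaps, having the following property. There are positive integers $k_j$ divisible by $\kappa$ and even integers $d_j$ such that, for every $j$,
\begin{enumerate}
\item $|k_ja_j-T|<\epsilon$ and $|k_j\Delta_j-d_j|<\epsilon$;
\item $\mu(x_j^{k_j+\ell})=d_j+\mu(x_j^\ell)$ for $1\le\ell\le\ell_0$;
\item $\mu(x_j^{k_j-1})=d_j+\mu(x_j)-I_+(x_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A linear flow on a torus returns to any neighborhood of the origin with bounded gaps. Apply this to the flow whose coordinates are the numbers $T/(\kappa a_j)$ and $T\theta_i/(2a_j)$ modulo $1$, where $\theta_i$ runs over the angles of $x_j$. We obtain multiples $k_j$ of $\kappa$ such that $k_ja_j$ is as close as we like to $T$, and each $k_j\theta_i$ is as close as we like to an even integer $p_i$. If $\theta_i$ is rational, then $k_j\theta_i=p_i$.

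Fix $j$, write $k=k_j$, and let $I_i$ be the value of $I$ on $(\theta_{i-1},\theta_i)$. Then
\[
d_j=\sum_{i=1}^rI_i\,(p_i-p_{i-1})
\]
is even and close to $k\Delta_j$, which gives (1).

For $1\le\ell\le\ell_0$, the numbers $(k+\ell)\theta_i-p_i$ and $\ell\theta_i$ have the same integer part, and one is an integer if and only if the other is. Compare the sums \eqref{eq:bott} for $m=k+\ell$ and for $m=\ell$. The first has $p_i-p_{i-1}$ more terms in the $i$th interval, and the two have the same terms at the angles $\theta_i$. Since $k$ is even, this gives (2).

For $i\ge1$, the number $(k-1)\theta_i$ lies strictly between $p_i-1$ and $p_i$. So the sum for $m=k-1$ has $p_1-1$ terms in the first interval, $p_i-p_{i-1}$ terms in each later one, and no others. This gives (3).
\end{proof}

We call these $T$ \emph{recurrence times}. We always take $\ell_0\min_ja_j>B+2$, and take $\epsilon$ so small that
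\[
2\epsilon<\min_ja_j,\qquad 2\epsilon\bigl(1+\max_j\Delta_j/a_j\bigr)<1.
\]
Then $T\pm\epsilon$ are regular, and the chords with length between them are the $x_j^{k_j}$. Moreover, $d_j=d_l$ whenever $\Delta_j/a_j=\Delta_l/a_l$.

\begin{lemma}\label{lem:parity}
Let $T$ be a sufficiently large recurrence time. If $V^i_{T+\epsilon}\ne0$, then $i=d_j+n$ for some $j$ such that $x_j$ has a visible iterate. In particular,
\[
\chi(V_{T+\epsilon})=(-1)^n\dim V_{T+\epsilon}.
\]
\end{lemma}

\begin{proof}
By the first inequality in Proposition~\ref{prop:vanishing}, we have $C^i(x_j^{k_j+\ell})\ne0$ for some $j$ and some $1\le\ell\le\ell_0$. Hence
\[
i\ge\mu(x_j^{k_j+\ell})=d_j+\mu(x_j^\ell)\ge d_j+n.
\]
By the second inequality, $C^{i-1}(x_l^m)\neq0$ for some $l$ and some $m$ with $k_l-\ell_0\le m\le k_l$. By \eqref{eq:support} and \eqref{eq:mean}, this gives $i\le k_l\Delta_l+n$, and so $i\le d_l+n$.

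The same two formulas show that $i$ differs from each of $T\Delta_j/a_j$ and $T\Delta_l/a_l$ by an amount bounded independently of $T$. There are only finitely many such ratios, so for large $T$ these two coincide. Hence $d_j=d_l$, and $i=d_j+n$.
\end{proof}

\subsection{The Euler characteristic}
For small $t>0$, interpolating linearly between $H$ and $\pi|z|^2/2$ creates no chords. Indeed, for any positive conical Hamiltonian, $q\cdot p$ strictly decreases along the flow at the nonzero points of $L$. By Proposition~\ref{prop:invariance}(1), it follows that $V_{0+}=\F$ in degree $n$.

\begin{proposition}\label{prop:rankone}
For every regular $t>0$, we have $\dim V_t=1$.
\end{proposition}

\begin{proof}
By \eqref{eq:periodic}, the local cohomology groups of all chords have uniformly bounded dimension. The number of chords with length in an interval of length $B+1$ is also bounded. By Proposition~\ref{prop:vanishing}, $\dim V_t$ therefore attains a finite maximum $M$. It does so on an open interval $J$ of regular times.

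Since $(\varphi^t)^*\varphi^t=\varphi^{2t}$, Proposition~\ref{prop:smith} shows that $\dim V_t=M$ for every regular $t$ in each of the intervals $2^iJ$, $i\ge0$. These intervals become arbitrarily long, while recurrence times have bounded gaps. By Lemma~\ref{lem:parity}, we can thus find a recurrence time $T$ with
\[
\chi(V_{T+\epsilon})=(-1)^nM.
\]

Put $S=T+\epsilon$. Choose $\epsilon'<\epsilon$ smaller than the distance from $S$ to the set of chord lengths, and choose $\ell_0'\ge\ell_0$ with $\ell'_0\min_ja_j>S$. In the same way, we find a recurrence time $T'$ for these parameters, with integers $k_j'$ and $d_j'$, such that
\[
\chi(V_{T'+\epsilon'})=(-1)^nM.
\]
As $x_j$ runs over the prime chords, the assignment $x_j^\ell\mapsto x_j^{k_j'+\ell}$ is a bijection from the chords with length in $(0,S)$ to those with length in $(T'+\epsilon',T'+S)$. By \eqref{eq:periodic} and Lemma~\ref{lem:recurrence}(2), it shifts local cohomology by the even number $d_j'$. The time $T'+S$ is regular, and \eqref{eq:les} gives
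\[
\chi(V_{T'+S})-\chi(V_{T'+\epsilon'})=\chi(V_S)-\chi(V_{0+})=(-1)^n(M-1).
\]
Hence $2M-1=|\chi(V_{T'+S})|\le M$, so $M\le1$. Since $\dim V_t$ is odd by \eqref{eq:odd}, the result follows.
\end{proof}

Let $\delta(t)$ be the degree in which $V_t$ is supported, so that $\delta(0+)=n$.

\begin{corollary}\label{cor:steps}
If there is no visible chord of length $t$, then $\delta(t+)=\delta(t-)$. Otherwise, there is exactly one antipodal pair of them, and $\delta(t+)=\delta(t-)+1$. In this case, each of the two has local cohomology $\F$ in degree $\delta(t-)$, and they lie on a single brake orbit, which is invariant under $z\mapsto-z$.
\end{corollary}

\begin{proof}
The map $V_{t+}\to V_{t-}$ is either an isomorphism or zero. In the first case, $C_t=0$. In the second, \eqref{eq:les} shows that $C_t$ has two generators, in degrees $\delta(t-)$ and $\delta(t+)-1$. Since $C(y)\cong C(-y)$ for every chord $y$, the visible chords form a single antipodal pair, and the two degrees agree.

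Let $x^m$ be one of them, with $x$ prime, and let $m'$ be the odd part of $m$. By the last claim of Lemma~\ref{lem:GM}, $\dim C(x^{m'})$ is odd. So $x^{m'}$ is visible, and hence so is its reflection $\bar x^{m'}\neq x^{m'}$. By the uniqueness just proved, applied at the length of $x^{m'}$, we must have $\bar x=-x$.
\end{proof}

\subsection{Counting the orbits}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
By Corollary~\ref{cor:steps}, the essential orbits are invariant under $z\mapsto-z$. If two of them had commensurable periods, they would give two antipodal pairs of visible chords of the same length, which is impossible. It remains to show that the number $e$ of essential orbits is $n$.

Visible chords exist, by Proposition~\ref{prop:vanishing}. Let $y$ be a shortest one, and let $a$ be its length. Its local cohomology lies in degree $\delta(0+)=n$. Since $\mu(y)\ge n$, it follows from \eqref{eq:support} that $\mu(y)=n$. We add $y$ to the list $x_1,\dots,x_s$, enlarging $\kappa$ if necessary.

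If $x_j$ has a visible iterate, then by \eqref{eq:periodic} it has an arithmetic progression of them. At their lengths $t$, we have $\delta(t-)=t\Delta_j/a_j+O(1)$, by \eqref{eq:support} and \eqref{eq:mean}. As $\delta$ is monotone, this implies $\delta(t)/t\to\Delta_j/a_j$. So the ratio $\Delta_j/a_j$ is the same for all such $x_j$, and at a recurrence time they have a common value $d_j=d$.

Take $\epsilon$ so small that no chord has length in $(a,a+2\epsilon)$, and let $T$ be a large recurrence time. The $k_j$ are divisible by $\kappa$, so the visible chords with length in $(T-\epsilon,T+\epsilon)$ form one antipodal pair for each essential orbit. By Corollary~\ref{cor:steps} and Lemma~\ref{lem:parity},
\[
e=\delta(T+\epsilon)-\delta(T-\epsilon)=d+n-\delta(T-\epsilon).
\]
We claim that $\delta(T-\epsilon)=d$.

If $e=0$, then $\delta(T-\epsilon)=d+n\ge d$. If $e>0$, then $\delta(T-\epsilon)$ is the degree of the first visible chord $x_j^{k_j}$ in the window. This degree is at least $k_j\Delta_j>d-1$. In either case, $\delta(T-\epsilon)\ge d$.

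For the opposite inequality, let $k$ be the integer attached to $y$ in Lemma~\ref{lem:recurrence}. Since $\gcd(k-1,\kappa)=1$, the chord $y^{k-1}$ is visible by \eqref{eq:periodic}. Its local cohomology lies in degree
\[
\mu(y^{k-1})=d+n-I_+(y)\le d-1,
\]
where we have used Lemmas~\ref{lem:bott} and~\ref{lem:recurrence}(3). Hence $\delta\le d$ just after the time $(k-1)a$.

Suppose that some visible chord has length in $((k-1)a,T-\epsilon)$. It has the form $x_j^{k_j-\ell}$, where $x_j$ is prime, $\ell\ge1$, and $\ell a_j<a+2\epsilon$. By \eqref{eq:periodic}, the chord $x_j^\ell$ is visible too, so $\ell a_j=a$ by the choices of $y$ and $\epsilon$. Then $k_ja_j$ and $ka$ are multiples of $a_j$ which differ by less than $2\epsilon$, so they are equal. Our chord therefore has length exactly $(k-1)a$, a contradiction. Thus $\delta(T-\epsilon)\le d$. This proves the claim, and $e=n$.
\end{proof}

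\begin{proof}[Proof of Corollary~\ref{cor:flows}]
The first assertion is immediate from Theorem~\ref{thm:flows}. If the closed orbit $x^2$ is nondegenerate, then $\nu(x)=1$, and $x$ is visible. So under the nondegeneracy hypothesis, every brake orbit is essential.
\end{proof}

\section{Examples}\label{sec:examples}

We first check that the rate in Proposition~\ref{prop:growth} cannot be improved.

\begin{example}
Let $f$ be the time-one map of a strictly convex function of the height on $S^2=\CP^1$. Here $\RP^1$ is a great circle through the poles. Away from the poles, a point of $\RP^1$ is fixed by $f^k$ exactly when the rotation number of its parallel lies in $\frac1k\Z$, and these intersections are transverse. Their number grows linearly in $k$.
\end{example}

Kang's theorem \cite{Kang} has an additional feature: even a non-symmetric periodic point forces infinitely many symmetric ones. The next two examples show that this fails in higher dimensions, for both maps and flows.

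\begin{example}
Let $J$ be the moment map of the circle action $[z_0:e^{2\pi it}z_1:e^{-2\pi it}z_2]$ on $\CP^2$. The closed set
\[
Y=\{\operatorname{Im}(z_1z_2\bar z_0^2)=0\}
\]
is invariant under the action and under $R$, and it contains $\RP^2$. Let $\chi$ be a smooth function, also invariant under both, which vanishes near $Y$ and equals one on a nonempty open set. Take $\alpha$ irrational and $\alpha+\epsilon$ rational, and let $f$ be the time-one map of $(\alpha+\epsilon\chi)J$.

The map $f$ is reversible and has an open set of periodic points. On the other hand, every symmetric orbit meets $\RP^2$ or its preimage under the time-$1/2$ map. It therefore lies in $Y$, where $f$ agrees with the irrational rotation. So $f$ has exactly three symmetric periodic points.
\end{example}

\begin{example}
On $\C^3$, let $J_1=|z_1|^2+|z_3|^2$ and $J_2=|z_2|^2+|z_3|^2$. The ellipsoid $\{J_1+\sqrt2J_2=1\}$ has three closed orbits, all of them brake orbits. The cone
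\[
Y=\{\operatorname{Im}(z_1z_2\bar z_3)=0\}
\]
contains $L$, and it is invariant under the torus generated by $J_1$ and $J_2$. Let $\chi$ be a smooth function on $\C^3\smallsetminus\{0\}$ which is invariant under this torus, under $R$, and under multiplication by nonzero real numbers. Choose it to vanish near $Y$ and to equal one on a nonempty open set.

For small $\epsilon$ with $\sqrt2+\epsilon$ rational, the hypersurface
\[
\Sigma=\{J_1+(\sqrt2+\epsilon\chi)J_2=1\}
\]
is strictly convex, reversible, and centrally symmetric. It contains an open set of closed orbits. The trajectories starting on $L$ remain in $Y$, where the flow is unchanged, so $\Sigma$ has exactly three brake orbits. Thus Theorem~\ref{thm:flows} applies to hypersurfaces outside the scope of \cite{CGG}, where the total number of closed orbits is assumed to be finite.
\end{example}

\begin{thebibliography}{BSWX26}

\bibitem[All20]{Allais} S.~Allais, \emph{On the Hofer--Zehnder conjecture on $\CP^d$ via generating functions}, with an appendix by E.~Shelukhin, arXiv:2010.14172.

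\bibitem[BSWX26]{BSWX} S.~Bai, E.~Shelukhin, Y.~Wang, and G.~Xu, \emph{A proof of the Arnold--Givental conjecture}, arXiv:2608.27242.

\bibitem[Bot56]{Bott} R.~Bott, \emph{On the iteration of closed geodesics and the Sturm intersection theory}, Comm. Pure Appl. Math. \textbf{9} (1956), 171--206.

\bibitem[Bre72]{Bredon} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Cha84]{Chaperon} M.~Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris \textbf{298} (1984), 293--296.

\bibitem[CGG24]{CGG} E.~\c{C}ineli, V.~Ginzburg, and B.~G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures}, arXiv:2410.13093.

\bibitem[CGG26]{CGG2} E.~\c{C}ineli, V.~Ginzburg, and B.~G\"urel, \emph{On the Hofer--Zehnder conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

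\bibitem[Fra92]{Franks} J.~Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. \textbf{108} (1992), 403--418.

\bibitem[FK16]{FK} U.~Frauenfelder and J.~Kang, \emph{Real holomorphic curves and invariant global surfaces of section}, Proc. Lond. Math. Soc. \textbf{112} (2016), 477--511.

\bibitem[GGP20]{GGP} R.~Giamb\`o, F.~Giannoni, and P.~Piccione, \emph{Multiple orthogonal geodesic chords and a proof of Seifert's conjecture on brake orbits}, arXiv:2002.09687.

\bibitem[GS18]{GS} V.~Ginzburg and J.~Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. \textbf{29} (2018).

\bibitem[Giv90]{Givental} A.~Givental, \emph{Nonlinear generalization of the Maslov index}, Theory of singularities and its applications, Adv. Soviet Math., vol.~1, 1990, 71--103.

\bibitem[GM69a]{GrM1} D.~Gromoll and W.~Meyer, \emph{On differentiable functions with isolated critical points}, Topology \textbf{8} (1969), 361--369.

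\bibitem[GM69b]{GrM2} D.~Gromoll and W.~Meyer, \emph{Periodic geodesics on compact Riemannian manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.

\bibitem[GM25]{GM} G.~Guth and C.~Manolescu, \emph{Real Heegaard Floer homology}, arXiv:2504.09034.

\bibitem[Hen25]{Hendricks} K.~Hendricks, \emph{A note on real Heegaard Floer homology and localization}, preprint.

\bibitem[HZ94]{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem[Kan14]{Kang} J.~Kang, \emph{On reversible maps and symmetric periodic points}, arXiv:1410.3997.

\bibitem[KKK18]{KKK} J.~Kim, S.~Kim, and M.~Kwon, \emph{Equivariant wrapped Floer homology and symmetric periodic Reeb orbits}, arXiv:1811.08099.

\bibitem[KS21]{KS} A.~Kislev and E.~Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. \textbf{25} (2021), 3257--3350.

\bibitem[LZ09]{LZ0} C.~Liu and D.~Zhang, \emph{Iteration theory of $L$-index and multiplicity of brake orbits}, arXiv:0908.0021.

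\bibitem[LZ14]{LZ} C.~Liu and D.~Zhang, \emph{Seifert conjecture in the even convex case}, Comm. Pure Appl. Math. \textbf{67} (2014), 1563--1604.

\bibitem[LWY22]{LWY} H.~Liu, J.~Wang, and J.~Yan, \emph{Refinements of Franks' theorem and applications in Reeb dynamics}, arXiv:2202.11517.

\bibitem[LX26]{LX} P.~Liu and D.~Xie, \emph{Multiplicity of brake Reeb orbits on real prequantization bundles}, arXiv:2610.29917.

\bibitem[LZZ06]{LZZ} Y.~Long, D.~Zhang, and C.~Zhu, \emph{Multiple brake orbits in bounded convex symmetric domains}, Adv. Math. \textbf{203} (2006), 568--635.

\bibitem[LoZ02]{LongZhu} Y.~Long and C.~Zhu, \emph{Closed characteristics on compact convex hypersurfaces in $\R^{2n}$}, Ann. of Math. \textbf{155} (2002), 317--368.

\bibitem[MW89]{MW} J.~Mawhin and M.~Willem, \emph{Critical point theory and Hamiltonian systems}, Springer, 1989.

\bibitem[Sei48]{Seifert} H.~Seifert, \emph{Periodische Bewegungen mechanischer Systeme}, Math. Z. \textbf{51} (1948), 197--216.

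\bibitem[She22]{Shelukhin} E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. \textbf{195} (2022), 775--839.

\bibitem[Th\'e98]{Theret} D.~Th\'eret, \emph{Rotation numbers of Hamiltonian isotopies in complex projective spaces}, Duke Math. J. \textbf{94} (1998), 13--27.

\end{thebibliography}
\end{document}
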